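\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\M{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\olog{\omega_{\rm log}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[A Harer--Zagier formula for strata of differentials]{A Harer--Zagier formula for strata of differentials via $r$-th roots and Hurwitz numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for the orbifold Euler characteristic of every stratum of holomorphic or meromorphic $k$-differentials, for all $k$ and in all genera. Serre duality for the universal $r$-th root reduces the problem to Hurwitz numbers. The Harer--Zagier formula is a special case, and it is reproved along the way.

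As applications, we determine the sign of the Euler characteristic of every stratum of abelian differentials, find the large genus asymptotics uniformly over the holomorphic strata, and show that the Betti numbers of the strata of holomorphic abelian differentials grow faster than exponentially.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Euler characteristics of moduli spaces}
Throughout the paper $n\geq 1$, and
$$
N=2g-2+n>0,\qquad S(u)=\frac{\sinh(u/2)}{u/2}.
$$
Harer and Zagier~\cite{HZ} computed the orbifold Euler characteristic of the moduli space of smooth pointed curves:
\begin{equation}\label{eq:HZ}
\chi(\M_{g,n})=(-1)^{n-1}(N-1)!\,[u^{2g}]\,\frac{1}{S(u)^2}.
\end{equation}
They deduced that the cohomology of $\M_g$ grows faster than exponentially with $g$. Other proofs of~\eqref{eq:HZ} use matrix integrals~\cite{Pen,Kon} or Chiodo classes~\cite{GLN}.

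\subsection{Strata of differentials}
Let $k$ and $a=(a_1,\dots,a_n)$ be integers with $\sum a_i=kN$, and write $\olog=\omega_C(\sum x_i)$. We study the closed substack
\begin{equation}\label{eq:stratum}
\cH^k_g(a)=\Big\{(C,x_1,\dots,x_n)\in\M_{g,n}\ \Big|\ \olog^{\otimes k}\cong\cO_C\big({\textstyle\sum} a_ix_i\big)\Big\}.
\end{equation}
For $k\geq1$ it is the projectivized stratum of $k$-differentials with labelled zeros and poles of orders $m_i=a_i-k$. For $k=0$ it is the double ramification locus, and $\cH^0_g(0,\dots,0)=\M_{g,n}$.

The connected components of the strata of abelian differentials are known~\cite{KZ}, but the rest of their topology is poorly understood. Costantini, M\"oller, and Zachhuber~\cite{CMZ} expressed the Euler characteristic for $k=1$ as a sum over level graphs of intersection numbers on the space of multi-scale differentials, and evaluated it by computer in low genus. Their method was extended to $k$-differentials in~\cite{CMS}. Closed formulas were found for the minimal strata, $k=n=1$, by Costantini, Sauvaget, and Schmitt~\cite{CSS}, and for double ramification loci in genus one by Battistella and Nabijou~\cite{BN}. As far as we know, no closed formula was available for general strata.

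\subsection{The formula}
Our main result (see Theorem~\ref{thm:main}) is that

\medskip
\noindent
\emph{for all $g$, $k$, and $a$, the orbifold Euler characteristic of the stratum is}
\begin{equation}\label{eq:main}
\chi\big(\cH^k_g(a)\big)=(-1)^{n-1}(N-1)!\,[u^{2g}]\,\frac{\prod_{i=1}^n S(a_iu)}{S(u)^2\,S(ku)^{N}}.
\end{equation}

\medskip
There are no exceptional cases. The holomorphic and the meromorphic strata obey the same polynomial law, although they have different codimensions. For $k=1$ the first values are as follows, in agreement with~\cite{CMZ}.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
(m_i) & (2) & (1,1) & (4) & (3,1) & (2,2) & (2,1,1) & (1,1,1,1) & (6)\\ \hline
\chi & -\frac1{40} & \frac1{30} & -\frac{55}{504} & \frac{16}{63} & \frac{15}{56} & -\frac67 & \frac{11}3 & -\frac{1169}{720}
\end{array}
$$

\subsection{Roots and Hurwitz numbers}
The proof takes place on the moduli space of $r$-th roots $\cS$ of $\olog^{\otimes s}(-\sum a_ix_i)$. Chiodo's formula~\cite{Chiodo} gives the Chern character of $R^\bullet\pi_*\cS$. Lewanski, Popolitov, Shadrin, and Zvonkine~\cite{LPSZ} related the resulting classes to topological recursion. For $s=0$ and $s=r$ they identified them with the Hodge classes in the formula of Johnson, Pandharipande, and Tseng~\cite{JPT} for orbifold Hurwitz numbers, which generalizes the ELSV formula~\cite{ELSV}. This identification compares the sections of a root of a divisor with the sections of its Serre dual.

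We use the same two spaces of sections, but integrate their \emph{dimensions} against the Euler characteristic. For $s=0$, the $r$-th power of a section is a meromorphic function, so the integral is a sum of Hurwitz numbers. The $r$-th power of a section of the Serre dual is an $r$-differential. By Riemann--Roch the two integrals differ by a multiple of $\chi(\M_{g,n})$. The three terms of this identity turn out to be the three residues of one rational differential form, and~\eqref{eq:main} follows. No compactification is needed.

We also obtain the integrals of $h^0(\cS)$ and $h^1(\cS)$ separately, for all $r$ and $s$ (Theorem~\ref{thm:roots}).

\subsection{Sign and growth}
We prove (see Theorems~\ref{thm:sign}, \ref{thm:asympt}, and~\ref{thm:betti}) that

\medskip
\noindent
\emph{the Euler characteristic of every non-empty stratum of abelian differentials is non-zero and has the sign $(-1)^{\dim}$. For holomorphic abelian differentials with zeros of orders $m_1,\dots,m_n\geq1$, both the orbifold and the ordinary Euler characteristic are asymptotic to
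$$
(-1)^n\,\frac{2\,(2g-4+n)!}{(\log g)^2\,\prod_{i=1}^n(m_i+1)}
$$
as $g\to\infty$, uniformly in $n$ and $m_1,\dots,m_n$.}

\medskip
The tautological ring of such a stratum is generated by one divisor class~\cite{Chen}. So in large genus almost all of its cohomology is non-tautological. Theorem~\ref{thm:asympt} also covers holomorphic $k$-differentials for every fixed~$k$.

\subsection{Further remarks}
Formula~\eqref{eq:main} counts all components of a stratum together. For $k\geq2$, the stratum is the disjoint union of the primitive loci in $\c H^{k/j}_g(a/j)$, where $j$ runs over the common divisors of $k,a_1,\dots,a_n$. Hence M\"obius inversion gives the Euler characteristic of the primitive locus. We do not separate the components of even and odd spin parity; Remark~\ref{rem:spin} states a conjecture for them.

The methods of Section 3 are standard in Hurwitz theory. The new ingredients are the passage from functions to differentials and the residue computation in Section 4.

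\subsection{Plan of the paper}
In Section 2 we express integrals over the spaces of roots through the strata. In Section 3 we treat the case $k=0$ by means of Hurwitz numbers. In Section 4 we prove the main formula. In Section 5 we study its sign and asymptotics, and in Section 6 we pass to the ordinary Euler characteristic.

\section{Strata and spaces of roots}

In this Section we fix the conventions and prove the two geometric identities on which the paper rests.

\subsection{Euler integration}
All stacks are separated Deligne--Mumford stacks of finite type over $\C$. Let $X_m$ be the set of points with exactly $m$ automorphisms in the coarse space of $X$, and let $e$ denote the ordinary Euler characteristic. Then $\chi(X)=\sum_m e(X_m)/m$. For a constructible function $\phi$ on $X$ we put
$$
\int_X\phi\,d\chi=\sum_c c\,\chi\big(\phi^{-1}(c)\big).
$$
We use two standard properties, see, e.g.,~\cite{Joyce}. The function $\chi$ is additive over stratifications, and for a morphism $p\colon Y\to X$ we have
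\begin{equation}\label{eq:fubini}
\chi(Y)=\int_X\chi\big(p^{-1}(x)\big)\,d\chi .
\end{equation}
In particular, $\chi$ is multiplicative in finite \'etale covers, and $\chi(\M_{0,n})=(-1)^{n-1}(n-3)!$.

\subsection{Sections of roots}
Let $r\geq1$, $s$, and $a_1,\dots,a_n$ be integers such that
\begin{equation}\label{eq:degree}
d=\frac{sN-\sum a_i}{r}
\end{equation}
is an integer. Let $\cR^{r,s}_g(a)$ parametrize smooth pointed curves with an isomorphism class of line bundles $\cS$ such that $\cS^{\otimes r}\cong\olog^{\otimes s}(-\sum a_ix_i)$. It is an \'etale cover of $\M_{g,n}$ of degree $r^{2g}$, and $\deg\cS=d$. We put
$$
Z^{r,s}_g(a)=\int_{\cR^{r,s}_g(a)}h^0(\cS)\,d\chi .
$$
This number vanishes for $d<0$. We write $r-a$ for $(r-a_1,\dots,r-a_n)$.

\begin{lemma}\label{lem:serre}
We have:
$$
Z^{r,s}_g(a)-Z^{r,r-s}_g(r-a)=(d+1-g)\,r^{2g}\,\chi(\M_{g,n}).
$$
\end{lemma}

\begin{proof}
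The $r$-th power of $\omega_C\otimes\cS^{-1}$ is $\olog^{\otimes(r-s)}(-\sum(r-a_i)x_i)$. Thus $\cS\mapsto\omega_C\otimes\cS^{-1}$ identifies $\cR^{r,s}_g(a)$ with $\cR^{r,r-s}_g(r-a)$. It remains to integrate the identity $h^0(\cS)-h^0(\omega_C\otimes\cS^{-1})=d+1-g$.
\end{proof}

\begin{lemma}\label{lem:strat}
We have:
\begin{equation}\label{eq:strat}
Z^{r,s}_g(a)=\sum_{\ell\geq0}\frac1{\ell!}\sum_{e,f}\chi\big(\cH^s_g(a_1+re_1,\dots,a_n+re_n,\,s+rf_1,\dots,s+rf_\ell)\big),
\end{equation}
where the inner sum runs over the integers $e_i\geq0$ and $f_j\geq1$ with $\sum e_i+\sum f_j=d$. In particular, $Z^{r,s}_g(a)=\chi(\cH^s_g(a))$ if $d=0$.
\end{lemma}

\begin{proof}
The linear system $|\cS|$ has Euler characteristic $h^0(\cS)$. By~\eqref{eq:fubini}, $Z^{r,s}_g(a)$ is therefore the Euler characteristic of the stack of pointed curves with an effective divisor $D$ such that $\cO(rD)\cong\olog^{\otimes s}(-\sum a_ix_i)$. Write
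$$
D=\sum_{i=1}^ne_ix_i+\sum_{j=1}^\ell f_jy_j,
$$
where the points $y_j$ are distinct from each other and from the $x_i$. Ordering the $y_j$ gives a cover of degree $\ell!$. If we regard them as additional marked points, $\olog$ is twisted by $\sum y_j$, and the condition on $D$ becomes the equation of the stratum in~\eqref{eq:strat}.
\end{proof}

\section{Double ramification loci and Hurwitz numbers}

In this Section we prove~\eqref{eq:main} for $k=0$ and $a\neq0$. We use the functions
$$
\sigma_a(u)=uS(au)=\int_{-u/2}^{u/2}e^{a\xi}\,d\xi ,
$$
so that $\sigma_0=u$ and $\sigma_1=2\sinh(u/2)$. The right hand side of~\eqref{eq:main} is
\begin{equation}\label{eq:E}
E^k_g(a)=(-1)^{n-1}(N-1)!\,\Res_{u=0}\ \frac{\prod_{i=1}^n\sigma_{a_i}}{\sigma_k^N}\,\frac{du}{u\,\sigma_1^2}.
\end{equation}

\subsection{Stratification by branch points}
Let $g\geq1$, and suppose that $\sum a_i=0$ and that no $a_i$ is zero. Denote by $h_j$ the Hurwitz number that counts the maps $f\colon C\to\mathbb{P}^1$ such that $C$ is connected of genus $g$, the divisor of $f$ is $\sum a_ix_i$, and the set of branch points of $f$ in $\C^*$ is a given set of $j$ points. The ramification over these points is arbitrary. Each $(C,x_1,\dots,x_n,f)$ is weighted by the inverse of its number of automorphisms. Since $g\geq1$, we have $h_0=0$.

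\begin{lemma}\label{lem:branch}
We have $\chi(\cH^0_g(a))=\sum_{j\geq1}(-1)^{j-1}h_j/j$.
\end{lemma}

\begin{proof}
A point of $\cH^0_g(a)$ determines $f$ up to a scalar. The locus where $f$ has $j$ branch points in $\C^*$ maps to $[\M_{0,j+2}/\mathfrak{S}_j]$. By the Riemann existence theorem, all fibers are finite groupoids of cardinality $h_j$. The base has Euler characteristic $(-1)^{j-1}(j-1)!/j!$, and we apply~\eqref{eq:fubini}.
\end{proof}

\subsection{Schur functions}
Let $s_\lambda(p)$ be the Schur functions in the power sums $p_1,p_2,\dots$, and let $c(\square)$ be the content of a box of $\lambda$. We recall two facts.

First, by a theorem of Jucys~\cite{Jucys}, the central element $\sum_{\gamma}\hbar^{|\gamma|}\gamma$ of the group algebra of the symmetric group acts on the representation $\lambda$ by $\prod_{\square\in\lambda}(1+\hbar c(\square))$. Here $|\gamma|$ is the number of letters minus the number of cycles. Consider the series
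$$
\tau_t=\sum_\lambda s_\lambda(p)\,s_\lambda(p')\prod_{\square\in\lambda}\big(1+\hbar c(\square)\big)^t .
$$
Let $t\geq0$ be an integer. By the Frobenius formula, $\log\tau_t$ counts the connected covers of $\mathbb{P}^1$ that are unramified away from $0$, $\infty$, and $t$ further fixed points. The variables $p$ and $p'$ record the profiles over $0$ and $\infty$, and $\hbar$ records the total ramification over the $t$ points; see~\cite{GJ}.

Second, the operator
\begin{equation}\label{eq:vertex}
[w^0]\ \exp\Big(\sum_{m\geq1}\sigma_m(u)\,w^mp_m\Big)\exp\Big(\sum_{m\geq1}\sigma_m(u)\,w^{-m}\,m\frac{\partial}{\partial p_m}\Big)
\end{equation}
multiplies $s_\lambda(p)$ by $1+\sigma_1(u)^2\sum_{\square\in\lambda}e^{uc(\square)}$. It is the bosonic form of $\sigma_1(u)\,\mathcal{E}_0(u)$, where $\mathcal{E}_0$ is the operator of Okounkov and Pandharipande~\cite[Section 2]{OP}.

\begin{lemma}\label{lem:DR}
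Let $\sum a_i=0$ and $a\neq0$. Then $\chi(\cH^0_g(a))=E^0_g(a)$.
\end{lemma}

\begin{proof}
For $g=0$ the locus is $\M_{0,n}$ and the claim is clear, so let $g\geq1$. Adding a marked point with $a_{n+1}=0$ multiplies both sides by $-N$. Hence we may assume that no $a_i$ is zero.

Let $\partial$ denote the operation that applies $\partial/\partial p_{a_i}$ for each $a_i>0$, applies $\partial/\partial p'_{-a_i}$ for each $a_i<0$, and then sets $p=p'=0$. By the Riemann--Hurwitz formula, the total ramification of our covers over $\C^*$ is $N$. A cover counted by $\log\tau_t$ is branched over some $j$ of the $t$ points. Therefore
$$
[\hbar^N]\,\partial\log\tau_t=\sum_{j\geq1}\binom tj h_j .
$$
Both sides are polynomials in $t$. The derivative of $\binom tj$ at $t=0$ is $(-1)^{j-1}/j$, so Lemma~\ref{lem:branch} gives
\begin{align}\label{eq:logG}
\chi\big(\cH^0_g(a)\big)&=[\hbar^N]\ \partial\,\frac1{\tau_0}\sum_\lambda s_\lambda(p)s_\lambda(p')\sum_{\square\in\lambda}\log\big(1+\hbar c(\square)\big)\\ \notag
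&=(-1)^{N-1}(N-1)!\,[u^N]\ \partial\,\frac1{\tau_0}\sum_\lambda s_\lambda(p)s_\lambda(p')\sum_{\square\in\lambda}e^{uc(\square)} .
\end{align}
Now we apply~\eqref{eq:vertex} to the Cauchy kernel $\tau_0=\exp\sum_m p_mp'_m/m$. We obtain
\begin{multline*}
1+\frac{\sigma_1^2}{\tau_0}\sum_\lambda s_\lambda(p)s_\lambda(p')\sum_{\square\in\lambda}e^{uc(\square)}\\
=[w^0]\exp\sum_{m\geq1}\sigma_m\,\big(p_mw^m+p'_mw^{-m}\big).
\end{multline*}
The operation $\partial$ sends the right hand side to $\prod_i\sigma_{a_i}$. So~\eqref{eq:logG} equals $(-1)^{N-1}(N-1)!\,[u^N]\,\sigma_1^{-2}\prod_i\sigma_{a_i}$. This is $E^0_g(a)$, since $N\equiv n \bmod 2$.
\end{proof}

\section{Serre duality and residues}

In this Section we show that the numbers $E^k_g(a)$ satisfy the same relations as the Euler characteristics, and deduce the main theorem.

\subsection{A rational function}
Let $r$, $s$, $a$, and $d$ be as in~\eqref{eq:degree}. For an integer $b$ we put
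$$
I_b(q,u)=\int_{-u/2}^{u/2}\frac{e^{b\xi}\,d\xi}{1-qe^{r\xi}}=\sum_{e\geq0}q^e\sigma_{b+re}(u),
$$
and we define
\begin{equation}\label{eq:R}
R^{r,s}_a(q)=(-1)^{n-1}(N-1)!\,\Res_{u=0}\ \frac{\prod_{i=1}^nI_{a_i}}{I_s^N}\,\frac{du}{u\,\sigma_1^2}.
\end{equation}
The quotient $(1-q)I_b/u$ is a power series in $u$ with constant term $1$, and its coefficients are polynomials in $1/(1-q)$. Hence $R^{r,s}_a(q)$ is a Laurent polynomial in $1-q$.

\begin{lemma}\label{lem:sum}
If every $\chi(\cH^s_g(\cdots))$ on the right hand side of~\eqref{eq:strat} is replaced by $E^s_g(\cdots)$, the sum becomes $[q^d]\,R^{r,s}_a(q)$. Here we expand at $q=0$.
\end{lemma}

\begin{proof}
We weight each term by $q^{\sum e_i+\sum f_j}$ and use~\eqref{eq:E}, with $n+\ell$ and $N+\ell$ in place of $n$ and $N$. The sum over $e_i$ gives $I_{a_i}$, and the sum over $f_j$ gives $I_s-\sigma_s$. The sum over $\ell$ is then a binomial series:
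$$
\sum_{\ell\geq0}(-1)^\ell\,\frac{(N+\ell-1)!}{\ell!}\,\frac{(I_s-\sigma_s)^\ell}{\sigma_s^{N+\ell}}=\frac{(N-1)!}{I_s^N}. \qedhere
$$
\end{proof}

\subsection{Three residues}
The next lemma is the counterpart of Lemma~\ref{lem:serre}. We abbreviate $E^0_g(0,\dots,0)$ to $E_{g,n}$; this is the right hand side of~\eqref{eq:HZ}.

\begin{lemma}\label{lem:residues}
We have:
$$
[q^d]\,R^{r,s}_a(q)-[q^{2g-2-d}]\,R^{r,r-s}_{r-a}(q)=(d+1-g)\,r^{2g}\,E_{g,n}.
$$
\end{lemma}

\begin{proof}
The form $\Omega=R^{r,s}_a(q)\,q^{-d-1}dq$ has no poles outside $q=0,1,\infty$. Its residue at $q=0$ is $[q^d]R^{r,s}_a(q)$.

The substitution $\xi\mapsto-\xi$ gives $I_b(1/q,u)=-q\,I_{r-b}(q,u)$. Hence
$$
R^{r,s}_a(1/q)=q^{2-2g}\,R^{r,r-s}_{r-a}(q),
$$
and the residue at $q=\infty$ is $-[q^{2g-2-d}]R^{r,r-s}_{r-a}(q)$.

Near $q=1$ we put $q=e^{rx}$ and $u=xv$. Then $I_b=e^{-bx}J_b$, where
$$
J_b=\int_{x-xv/2}^{x+xv/2}\frac{e^{b\xi}\,d\xi}{1-e^{r\xi}} .
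$$
The function $J_b/v$ is holomorphic and non-zero near $x=v=0$. Since
$$
\frac{e^{b\xi}}{1-e^{r\xi}}=-\frac1{r\xi}\Big(1+\big(b-\tfrac r2\big)\xi+O(\xi^2)\Big),
$$
we have
$$
J_b=-\frac1r\Big(T+\big(b-\tfrac r2\big)xv+O(x^2)\Big),\qquad T=\log\frac{1+v/2}{1-v/2}.
$$
By~\eqref{eq:degree}, the exponentials $e^{-bx}$ combine to $q^d$, and
$$
\sum_{i=1}^n\big(a_i-\tfrac r2\big)-N\big(s-\tfrac r2\big)=-r(d+1-g).
$$
Therefore
$$
q^{-d}\,\frac{\prod_i I_{a_i}}{I_s^N}=r^{2g-2}\,T^{2-2g}\Big(1-r(d+1-g)\frac{xv}{T}+O(x^2)\Big).
$$
We also have $dq/q=r\,dx$ and, for fixed $x$,
$$
\frac{du}{u\,\sigma_1(u)^2}=\frac{dv}{x^2v^3}\big(1+O(x^2)\big).
$$
Collecting the coefficient of $dx/x$, we get
$$
\Res_{q=1}\Omega=-(d+1-g)\,r^{2g}\,(-1)^{n-1}(N-1)!\,\Res_{v=0}\frac{dv}{v^2\,T^{2g-1}} .
$$
Finally, $v=2\tanh(T/2)$ implies $dv/v^2=dT/\sigma_1(T)^2$, so the last residue is $[T^{2g}]\,S(T)^{-2}$. Thus the residue of $\Omega$ at $q=1$ is $-(d+1-g)r^{2g}E_{g,n}$. The sum of the three residues is zero.
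\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $n\geq1$, $N=2g-2+n>0$, and let $k,a_1,\dots,a_n$ be integers with $\sum a_i=kN$. Then
$$
\chi\big(\cH^k_g(a)\big)=(-1)^{n-1}(N-1)!\,[u^{2g}]\,\frac{\prod_{i=1}^n S(a_iu)}{S(u)^2\,S(ku)^{N}}.
$$
\end{theorem}

\begin{proof}
We first complete the case $k=0$. By Lemma~\ref{lem:DR}, only the equality $\chi(\M_{g,n})=E_{g,n}$ is missing. Take $r=1$, $s=0$, $d=2g+1$, and $a=(-d,0,\dots,0)$. Exactly one stratum in~\eqref{eq:strat} has all its entries equal to zero, namely the one with $e_1=d$ and $\ell=0$. Lemmas~\ref{lem:DR} and~\ref{lem:sum} give
$$
Z^{1,0}_g(a)=[q^d]\,R^{1,0}_a(q)+\chi(\M_{g,n})-E_{g,n}.
$$
Since $2g-2-d<0$, the second terms in Lemmas~\ref{lem:serre} and~\ref{lem:residues} vanish. So the last equation reads
$$
(g+2)\,\chi(\M_{g,n})=(g+2)\,E_{g,n}+\chi(\M_{g,n})-E_{g,n},
$$
and $\chi(\M_{g,n})=E_{g,n}$.

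Now let $k\geq1$. Take $r=s=k$, so that $d=0$. The case $k=0$ and Lemmas~\ref{lem:strat} and~\ref{lem:sum} show that
$$
Z^{k,0}_g(k-a)=[q^{2g-2}]\,R^{k,0}_{k-a}(q).
$$
Comparing Lemmas~\ref{lem:serre} and~\ref{lem:residues}, we get $Z^{k,k}_g(a)=R^{k,k}_a(0)$. The left hand side is $\chi(\cH^k_g(a))$ by Lemma~\ref{lem:strat}. The right hand side is $E^k_g(a)$, because $I_b(0,u)=\sigma_b(u)$.

The case $k<0$ follows, since both sides are invariant under $(k,a)\mapsto(-k,-a)$.
\end{proof}

\begin{theorem}\label{thm:roots}
For all $r$, $s$, $a$, and $d$ as in~\eqref{eq:degree} we have:
$$
\int_{\cR^{r,s}_g(a)}h^0(\cS)\,d\chi=\Res_{q=0}\frac{R^{r,s}_a(q)\,dq}{q^{d+1}},\quad
\int_{\cR^{r,s}_g(a)}h^1(\cS)\,d\chi=-\Res_{q=\infty}\frac{R^{r,s}_a(q)\,dq}{q^{d+1}}.
$$
\end{theorem}

\begin{proof}
The first equality follows from Theorem~\ref{thm:main} and Lemmas~\ref{lem:strat} and~\ref{lem:sum}. The second is the first one for $(r,r-s,r-a)$, by the computation of the residue at infinity in Lemma~\ref{lem:residues}.
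\end{proof}

\begin{remark}\label{rem:spin}
If $k$ and all $a_i$ are odd, the stratum splits into an even and an odd part according to the spin parity. We conjecture that $\chi^{\rm even}-\chi^{\rm odd}$ is obtained from~\eqref{eq:main} by multiplying the series in $u$ by $2^{-g}\cosh^2(u/2)$. For $k=1$ and $(m_i)=(2),(4),(2,2)$ this gives $\frac1{40}$, $\frac{43}{504}$, $-\frac{13}{56}$. These values are correct, as one sees from the Euler characteristics $-\frac1{40}$, $-\frac1{84}$, $\frac1{56}$ of the hyperelliptic components. We do not have a proof in general, and we do not use the conjecture.
\end{remark}

\section{Sign and large genus asymptotics}

In this Section we rewrite the main formula in ways that exhibit its sign and its size.

\subsection{An integral representation}

\begin{lemma}\label{lem:integral}
Let $k\geq1$, let all $a_i\geq1$, and put $\zeta=e^{\pi\sqrt{-1}/k}$. Then
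\begin{multline}\label{eq:integral}
\chi\big(\cH^k_g(a)\big)=(-1)^{n-1}\frac{2k^N(N-1)!}{\pi\prod_i a_i}\\
\times\int_0^1\operatorname{Im}\left(\frac{\zeta\prod_i\big(1-(\zeta t)^{a_i}\big)}{(1-\zeta t)^2\big(|\log t|-\pi\sqrt{-1}/k\big)}\right)\frac{dt}{(1+t^k)^N}.
\end{multline}
For $k=1$ this reads
\begin{equation}\label{eq:integral1}
\chi\big(\cH^1_g(a)\big)=(-1)^{n}\,\frac{2(N-1)!}{\prod_i a_i}\int_0^1\frac{\prod_i\big(1-(-t)^{a_i}\big)}{(1+t)^{N+2}}\,\frac{dt}{\pi^2+(\log t)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $v=e^{-u}$. Since $\sum a_i=kN$, we have
$$
F(u):=\frac{\prod_i\sigma_{a_i}}{\sigma_k^N\sigma_1^2}=\frac{k^N}{\prod_i a_i}\,\frac{v\prod_i(1-v^{a_i})}{(1-v)^2(1-v^k)^N}.
$$
The function $F$ is even and real on the real axis. In the strip $|\operatorname{Im}u|\leq\pi/k$ it decays exponentially and has no poles other than $u=0$. Integrating along the boundary of the strip and using the two symmetries, we get
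$$
\Res_{u=0}\frac{F(u)\,du}{u}=\frac2\pi\int_0^\infty\operatorname{Im}\frac{F(y-\pi\sqrt{-1}/k)}{y-\pi\sqrt{-1}/k}\,dy .
$$
It remains to substitute $t=e^{-y}$, so that $v=\zeta t$, and to apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{The sign}
A non-empty stratum $\cH^1_g(a)$ has dimension $N$ if all $a_i\geq1$, and dimension $N-1$ otherwise~\cite{FP}.

\begin{theorem}\label{thm:sign}
If $\cH=\cH^1_g(a)$ is non-empty, then $(-1)^{\dim\cH}\chi(\cH)>0$.
\end{theorem}

\begin{proof}
In the holomorphic case the integrand in~\eqref{eq:integral1} is positive, and $N\equiv n\bmod 2$.

In the meromorphic case we put $z=\tanh(u/2)$ and
$$
P_b(z)=\frac1{2z}\int_{1-z}^{1+z}w^{b-1}dw=\sum_{j\geq0}\binom{b-1}{2j}\frac{z^{2j}}{2j+1}.
$$
Since $1\pm z=e^{\pm u/2}/\cosh(u/2)$, we have $P_b=\sigma_b/(\sigma_1\cosh^{b-1}(u/2))$. Changing the variable in the residue~\eqref{eq:E}, we find
$$
\chi(\cH)=(-1)^{n-1}\,\frac{(N-1)!}{4^g}\,[z^{2g}]\,\frac{\prod_iP_{a_i}(z)}{P_0(z)} .
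$$
We have to show that this coefficient of $z^{2g}$ is positive. Every $P_b$ has constant term $1$ and non-negative coefficients, and all even coefficients of $P_0$ are positive. For $b<0$,
$$
\frac{P_b}{P_0}=\int_0^1(1+z)^{b\theta}(1-z)^{b(1-\theta)}d\theta
$$
is twice the even part of $\int_0^{1/2}(1-z^2)^{b\theta}(1-z)^{b(1-2\theta)}d\theta$. So its even coefficients are positive too. This proves the claim if some $a_i$ is negative, or if at least two $a_i$ are zero. In the remaining case the differential has one simple pole and no other poles, and the stratum is empty by the residue theorem.
\end{proof}

\subsection{Asymptotics}

\begin{theorem}\label{thm:asympt}
Fix $k\geq1$ and let $g\to\infty$. Uniformly in $n$ and $a$ with all $a_i\geq k+1$, we have:
\begin{align*}
\chi\big(\cH^1_g(a)\big)&\sim(-1)^n\,\frac{2\,(N-1)!}{N(\log N)^2\prod_ia_i},\\
\chi\big(\cH^k_g(a)\big)&\sim(-1)^{n-1}\,\frac{2k^N(N-1)!}{\Gamma(1-1/k)\,N^{1/k}\log N\,\prod_ia_i},\qquad k\geq2 .
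\end{align*}
\end{theorem}

For $k=1$ we have $2g-1\leq N\leq 4g-4$, so the first line is the formula given in the Introduction.

\begin{proof}
The assumption implies $n\leq kN/(k+1)$. Put $t=\theta N^{-1/k}$ and $\Pi=\prod_i(1-(\zeta t)^{a_i})$. For $0\leq t\leq1$ we have $|\Pi|\leq(1+t^k)^n$, whence
\begin{equation}\label{eq:dominate}
|\Pi|\,(1+t^k)^{-N}\leq(1+t^k)^{-N/(k+1)}\leq\exp\Big(-\frac{\theta^k}{2k+2}\Big).
\end{equation}
The other factors in~\eqref{eq:integral} are bounded in terms of $k$. So the range $t\geq N^{-1/(2k)}$ contributes $O(e^{-\sqrt N/(2k+2)})$ to the integral.

On the remaining range $|\log t|\geq(\log N)/(2k)$. For fixed $\theta$ and $N\to\infty$ we have
$$
|\log t|\sim\frac{\log N}{k},\qquad (1+t^k)^{-N}\to e^{-\theta^k},\qquad |\Pi-1|\leq(1+t^{k+1})^N-1\to0,
$$
uniformly in $n$ and $a$. We apply dominated convergence, with the bound~\eqref{eq:dominate}. The integral in~\eqref{eq:integral1} is asymptotic to $N^{-1}(\log N)^{-2}$. For $k\geq2$, the integral in~\eqref{eq:integral} is asymptotic to
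$$
\frac{k\sin(\pi/k)}{N^{1/k}\log N}\int_0^\infty e^{-\theta^k}d\theta=\frac{\pi}{\Gamma(1-1/k)\,N^{1/k}\log N}. \qedhere
$$
\end{proof}

\section{Cohomology of the strata}

In this Section $g\geq2$ and $\cH=\cH^1_g(a)$ with all $a_i\geq2$. Let $e(\cH)$ be the Euler characteristic of the coarse space, that is, the alternating sum of the rational Betti numbers $b_j(\cH)$. We compare $e(\cH)$ with $\chi(\cH)$ in the same way as Harer and Zagier did for $\M_g$. The correction terms are strata of $k$-differentials for various $k$, so Theorem~\ref{thm:main} applies to them.

\subsection{Curves with an automorphism}
The number $e(\cH)$ is the orbifold Euler characteristic of the inertia stack. Hence $e(\cH)-\chi(\cH)$ is the orbifold Euler characteristic of the stack of points of $\cH$ with a non-trivial automorphism $\gamma$.

Let $r$ be the order of $\gamma$ and $h$ the genus of $B=C/\langle\gamma\rangle$. The branch points $y_i$ of $C\to B$ are the images of $x_1,\dots,x_n$, which are totally ramified, and $c$ further points. Denote by $\chi_{r,h,c}$ the contribution of these automorphisms, and put $N'=2h-2+n+c$. Since $g\geq2$, we have $N'>0$.

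\begin{lemma}\label{lem:sector}
We have $|\chi_{r,h,c}|\leq r^{N'+3}\,4^{N'+1}\,(N'-1)!/c!$.
\end{lemma}

\begin{proof}
We order the $c$ further branch points, at the cost of a factor $1/c!$. The cover, with its generator $\gamma$, is given by a divisor $D=\sum\delta_iy_i$ with $0<\delta_i<r$ and by an $r$-th root $L$ of $\cO_B(D)$. It is the normalization of the locus in the total space of $L$ where the $r$-th power of the tautological section $w$ equals the equation of $D$. The numbers $\delta_1,\dots,\delta_n$ are prime to $r$, so the cover is connected for every $L$. The stack of these covers is a gerbe of degree $1/r$ over the space of the roots $L$.

The differential $\eta$ on $C$ with divisor $\sum(a_i-1)x_i$ is unique up to a scalar, so it is an eigenvector of $\gamma$. Thus $\eta$ is $w^{-j}$ times the pull-back of a meromorphic section of $\omega_B\otimes L^j$, for a unique $j\in\{0,\dots,r-1\}$. There are at most $r^{n+c+1}$ choices of $(\delta,j)$. Fix one that occurs. The divisor of $\eta$ determines the divisor $D'$ of this section, which is supported at the points $y_i$. So the condition for the cover to lie in $\cH$, with this value of $j$, is
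\begin{equation}\label{eq:eigen}
\omega_B\otimes L^j\cong\cO_B(D').
\end{equation}

Let $k$ be the order of $j$ in $\Z/r\Z$. As $L$ runs over the $r$-th roots of $\cO_B(D)$, the bundle $L^j$ runs $(r/k)^{2h}$ times over the $k$-th roots of $\cO_B(\frac{jk}rD)$. Therefore the locus~\eqref{eq:eigen} is an \'etale cover of degree $(r/k)^{2h}$ of the locus where $\omega_B^{\otimes k}\cong\cO_B(kD'-\frac{jk}rD)$. This is a stratum $\cH^k_h(a')$, namely that of the $k$-differential to which $\eta^k$ descends. Each $a'_i$ equals $k(m+1)/\rho$, where $\rho$ is the ramification index over $y_i$ and $m\geq0$ is the order of $\eta$ there. In particular, all $a'_i$ are positive.

We have $|S(u)|\leq e^{|u|/2}$ for all $u$, and $|S(u)|\geq1/2$ for $|u|\leq1$. Since $\sum a'_i=kN'$, Theorem~\ref{thm:main} and the Cauchy estimate on the circle $|u|=1/k$ give
$$
\big|\chi(\cH^k_h(a'))\big|\leq(N'-1)!\,k^{2h}\,e^{N'/2}\,2^{N'+2}\leq(N'-1)!\,k^{2h}\,4^{N'+1}.
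$$
We multiply by $(r/k)^{2h}$, by $r^{n+c+1}$, and by $1/c!$.
\end{proof}

\subsection{Growth of the Betti numbers}

\begin{theorem}\label{thm:betti}
As $g\to\infty$, we have $e(\cH)\sim\chi(\cH)$, uniformly in $n$ and $a$ with all $a_i\geq2$. Consequently,
$$
\sum_{j\equiv n\bmod2}b_j(\cH)\ \geq\ \big(2-o(1)\big)\,\frac{(2g-4+n)!}{(\log g)^2\prod_ia_i},
$$
and the right hand side grows faster than exponentially with $g$.
\end{theorem}

\begin{proof}
Put $M=2h-2+n\geq-1$, so that $N'=M+c$. The Riemann--Hurwitz formula gives $N\geq r(M+c/2)$. Hence
$$
M\leq N/2,\qquad N'\leq 2N/r+1\leq N+1 .
$$
Below, $A$ denotes absolute constants. We have $r\leq84(g-1)$ by the Hurwitz bound, and $r^{1/r}\leq2$. So $r^{N'+3}4^{N'+1}\leq A^N$. Moreover,
$$
\frac{(N'-1)!}{c!}\leq\frac{(M+1+c)!}{c!}\leq2^{N'+1}(M+1)! .
$$
The number of triples $(r,h,c)$ is bounded by a polynomial in $N$. Lemma~\ref{lem:sector} therefore gives
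$$
|e(\cH)-\chi(\cH)|\leq A^N\lfloor N/2+1\rfloor! .
$$
On the other hand, $\prod a_i\leq2^{\sum a_i}=2^N$. So Theorem~\ref{thm:asympt} gives $|\chi(\cH)|\geq A^{-N}(N-1)!$ for large $g$, and the ratio of the two bounds tends to zero. The inequality for the Betti numbers follows, since $e(\cH)$ has the sign $(-1)^n$ for large $g$.
\end{proof}

\end{document}
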